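\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{algo}[theorem]{Algorithm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sep}{\mathrm{sep}}

\begin{document}

\title{Directed Low-Diameter Decompositions:\\ A Faster Algorithm and a Superlogarithmic Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute directed low-diameter decompositions with loss factor $O(\log n\log\log n)$ in $O((m+n\log\log n)\log n)$ expected time, a $\log\log n$ factor faster than Li, Mowry, and Rao. We also prove that loss $O(\log n)$ is impossible: some unweighted directed graphs require loss $\Omega\big(\log n\sqrt{\log\log n/\log\log\log n}\big)$. The same lower bound holds for the integrality gap of directed feedback vertex set.
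\end{abstract}

\section{Introduction}

A low-diameter decomposition (LDD) of a weighted directed graph with parameter $\Delta$ is a random set of deleted edges with two properties. Every strongly connected component of what remains has weak diameter at most $\Delta$, and an edge of weight $w$ is deleted with probability at most $\ell(n)\cdot w/\Delta$. We would like both the \emph{loss factor} $\ell(n)$ and the running time to be small.

For undirected graphs, the optimal loss is $\Theta(\log n)$~\cite{Bar96}. The directed problem goes back to Seymour~\cite{Sey95}, who proved that a directed graph with fractional cycle packing number $\tau^*$ has a feedback vertex set of size $O(\tau^*\log\tau^*\log\log\tau^*)$, and that $\Omega(\tau^*\log\tau^*)$ can be necessary. Bernstein, Nanongkai, and Wulff-Nilsen~\cite{BNW22} obtained directed LDDs with loss $O(\log^2n)$ for their negative-weight shortest path algorithm, and Bringmann, Fischer, Haeupler, and Latypov~\cite{BFHL25} lowered the loss to $O(\log n\log\log n)$. Li~\cite{Li25} achieved this loss in $O((m+n\log\log n)\log^2n)$ time, and Li, Mowry, and Rao~\cite{LMR25} in $O((m+n\log\log n)\log n\log\log n)$ expected time. The best lower bound on the loss has been the undirected $\Omega(\log n)$, and whether $O(\log n)$ is achievable was left open~\cite{BFHL25}.

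Our first result improves the running time.

\begin{theorem}\label{thm:algo}
On graphs with non-negative integer weights that fit in a machine word, a directed LDD with loss $O(\log n\log\log n)$ can be sampled in $O((m+n\log\log n)\log n)$ expected time. The diameter bound holds with probability $1$.
\end{theorem}

Our second result rules out loss $O(\log n)$, regardless of running time. Write
\[ \Lambda(n)=\log n\cdot\sqrt{\frac{\log\log n}{\log\log\log n}}. \]

\begin{theorem}\label{thm:lower}
For every large $n$, there are an unweighted directed graph on $n$ vertices and a parameter $\Delta$ for which every LDD has loss $\Omega(\Lambda(n))$.
\end{theorem}

It follows from a statement about girth, the length of a shortest directed cycle.

\begin{theorem}\label{thm:girth}
For every large $n$, there is a directed graph with $N\le n$ vertices and finite girth $g$ in which every feedback vertex set has size $\Omega(\Lambda(n)\cdot N/g)$.
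\end{theorem}

Since $\tau^*\le N/g$, the bound in Seymour's theorem cannot be improved to $O(\tau^*\log\tau^*)$. Likewise, for infinitely many $k$, there are directed graphs without $k$ vertex-disjoint cycles whose feedback vertex sets have size $\Omega(k\Lambda(k))$. The previous lower bound for this Erd\H{o}s--P\'osa function was $\Omega(k\log k)$; see~\cite{GSS26}. We do not determine the optimal loss, which lies between $\Omega(\Lambda(n))$ and $O(\log n\log\log n)$.

\subsection{Preliminaries}
Let $G=(V,E,w)$ be a directed graph with distance function $d$. The \emph{weak diameter} of $U\subseteq V$ is $\max_{u,v\in U}d(u,v)$, measured in $G$. The out-ball and in-ball of radius $r$ around $t$ are $\{v:d(t,v)\le r\}$ and $\{v:d(v,t)\le r\}$. We use Thorup's integer priority queue~\cite{Tho04}, which supports insertion and decrease-key in $O(1)$ time and deletion in $O(\log\log n)$ time.

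We write $\mathrm H$ for entropy and $\mathrm I$ for mutual information, and use two standard facts. First, if $f$ is a function of independent variables $X_1,\dots,X_r$, then $\mathrm H(f)\le\sum_i\mathrm H(f\mid (X_j)_{j\ne i})$ (Han's inequality). Second, if $X$ takes at most $M$ values and the law of $(X,W)$ is within total variation distance $\eta$ of the product of its marginals, then
\begin{equation}\label{eq:fano}
\mathrm I(X;W)\le\eta\log M+\log2 .
\end{equation}
To see this, couple $W$ with a variable $W'$ independent of $X$ so that $\Pr[W\ne W']\le\eta$. Then reveal $W'$, the indicator of $W\ne W'$, and $W$, in that order.

\subsection{Our Techniques}

\paragraph{Smaller samples, and no heavy vertices.}
Our algorithm keeps the framework of~\cite{Li25,LMR25}. It carves balls around samples of doubly exponential size, in random order~\cite{CKR05}, and charges the cost to the shrinkage of recursive instances~\cite{Sey95}. We make two changes. First, we do not enlarge the samples by a logarithmic factor, because only the next sample needs to have small balls, not every vertex. Second, we do not detect heavy vertices. The intersection of the two balls around a sampled vertex is already a valid cluster, and the two differences are rarely large by antisymmetry. A similar split appears in reachability algorithms~\cite{Fin18}.

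\paragraph{Expanders at many time scales.}
The hard instance is built from subdivided expanders, each active during an interval of an artificial time axis. The intervals fall into $L$ classes of geometrically increasing length. An acyclic subgraph must cut many of the expanders by the end of their intervals, using deletions that cannot depend on expanders whose intervals have not begun. A cycle must travel across half of the $L$ active expanders, one at a time. If cutting all classes were as cheap as cutting one, the gap would be $\log n$. We show that it is $\Omega(\sqrt L)$ times more expensive.

\paragraph{Why deletions are hard to share.}
A wall of deleted vertices built for a short interval can be tilted so that it also crosses the expander of a longer interval. Since these walls are built one after another, their effects on the larger expander are orthogonal and nearly cancel. The cancellation can only be prevented by further walls, at a distance or a delay that identifies the longer class. Each class therefore either pays for its own walls or uses up a limited supply of such defects.

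\section{Main Algorithm}\label{sec:algo}

Let $T=\lceil\lg\lg n\rceil+1$, $a_i=(1-i/T)\Delta/2$, and $s_i=2^{2^i}$. We call the following procedure on $U=V$.

\begin{algo}
The input is a set $U$ of $N$ vertices. If $N\le1$, return.
\begin{enumerate}
\item Initialize the set of remaining vertices to $X=U$.
\item For rounds $i=0,1,\dots$, while $X\ne\emptyset$:
 \begin{enumerate}
 \item Let $U_i=X$, and sample $r_i\in[a_{i+1},a_i]$ uniformly.
 \item Sample a uniformly random sequence of $\min\{s_i,N\}$ distinct vertices of $U$. Those in $U_i$ are the \emph{pivots}.
 \item For each pivot $t$ in order, let $B^+$ and $B^-$ be its out-ball and in-ball of radius $r_i$ in $G[U_i]$.
  \begin{enumerate}
  \item Delete the edges of $G[X]$ that leave $B^+$ or enter $B^-$.
  \item Record the \emph{pieces} $X\cap(B^+\setminus B^-)$ and $X\cap(B^-\setminus B^+)$, and remove $B^+\cup B^-$ from $X$.
  \end{enumerate}
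 \end{enumerate}
\item Recurse on every piece.
\end{enumerate}
\end{algo}

The loop ends once $s_i\ge N$, so there are at most $T$ rounds. A piece does not contain its pivot, so the recursion terminates. After the deletions for a pivot, a surviving cycle of $G[X]$ lies entirely inside or outside each ball. Hence every final strongly connected component is a singleton or lies in some set $B^+\cap B^-$, and has weak diameter at most $\Delta$.

For $v\in U$, let $i(v)$ be the round in which $v$ leaves $X$. Let $N(v)$ be the size of the piece containing $v$, or $1$ if there is none.

\begin{lemma}\label{lem:progress}
If $N\ge2$, then $\E\big[2^{i(v)}\big]=O\big(\E[\lg(N/N(v))]\big)$ for every $v\in U$.
\end{lemma}
\begin{proof}
For $i\ge4$, call $t\in U_i$ \emph{bad} in round $i$ if one of its balls has more than $N/s_{i-2}$ vertices. Suppose its out-ball is this large. Then so is its out-ball of radius $a_i$ in $G[U_{i-1}]$. No pivot of round $i-1$ lies in the latter ball, since such a pivot would have removed $t$. As $s_{i-1}=s_{i-2}^2$, this has probability at most $\exp(-s_{i-2})$. In-balls are symmetric. Each vertex is sampled in round $i$ with probability at most $s_i/N$, so that round has a bad pivot with probability at most $\epsilon_i=2s_i\exp(-s_{i-2})$. Note that $\sum_{i\ge4}\epsilon_i<1/4$ and $\sum_{i\ge4}2^i\epsilon_i=O(1)$.

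For $i\le3$, call $t$ bad if $B^+\setminus B^-$ or $B^-\setminus B^+$ has more than $(1-\eta)N$ vertices, where $\eta=1/5000$. Fix $U_i$ and $r_i$, and let $Y$ be the set of vertices that are bad for the first reason. The relation ``$t'$ lies in the out-ball of $t$ but not in its in-ball'' is antisymmetric, and each $t\in Y$ is related to more than $|Y|-\eta N$ members of $Y$. Hence $|Y|\le2\eta N$. The second reason is symmetric. These rounds sample at most $278$ vertices in total, so they have a bad pivot with probability at most $278\cdot4\eta<1/4$.

With probability at least $1/2$ there is no bad pivot, and then $N(v)\le(1-\eta)N$. Thus $\E[\lg(N/N(v))]=\Omega(1)$. Moreover, if $i(v)\ge4$ and round $i(v)$ has no bad pivot, then $2^{i(v)}\le4\lg(N/N(v))$. Therefore $\E[2^{i(v)}]\le4\,\E[\lg(N/N(v))]+O(1)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algo}]
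Call a pivot $t$ an \emph{out-record} for $v\in U_i$ if its distance to $v$ in $G[U_i]$ is smaller than that of every earlier pivot of the round. Define in-records symmetrically. The pivots come in random order, so given $U_i$, the vertex $v$ has $O(\log s_i)=O(2^i)$ records in expectation. Over one call this sums to $O(\E[2^{i(v)}])$. By Lemma~\ref{lem:progress} and induction on $N$, each vertex has $O(\log n)$ records in expectation over the whole recursion.

Suppose $(u,v)$ is deleted because it leaves the out-ball of $t$. Since $u$ was still in $X$, the pivot $t$ is an out-record for $u$. Also $r_i$ lies in an interval of length $w(u,v)$ that starts at the distance from $t$ to $u$. Given the pivots and their order, this has probability at most $2Tw(u,v)/\Delta$ per record. In-balls are symmetric, so the loss is $O(T\log n)=O(\log n\log\log n)$.

To compute $X\cap B^+$, we use the pruned Dijkstra search of~\cite{Coh97,Li25}. Keep distance labels throughout the round, and relax an edge only if this strictly lowers a label to a value at most $\lfloor r_i\rfloor$. If $t$ is an out-record for $v$, it is one for every vertex on a shortest path from $t$ to $v$. So the search scans exactly the vertices of $B^+$ for which $t$ is an out-record, and these include $X\cap B^+$. A scan of $v$ costs $O(\deg(v)+\log\log n)$. The remaining work is proportional to the degrees of the vertices of $U_i$ in each round, plus $O(N)$ per call for sampling. Summing over vertices gives the running time.
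\end{proof}

\section{The Hard Instance}\label{sec:instance}

Fix a large integer $L$, and put
\[ R=L^2,\qquad k=R^4,\qquad J=k^L . \]
Let $Q\ge J^{400}$ be an integer, let $S=\lfloor Q^{L/4}\rfloor$, and let $p_1,\dots,p_L$ be distinct primes in $[Q,2Q]$. Asymptotic notation refers to $L\to\infty$ and is uniform in $Q$.

We call $1,\dots,J$ \emph{times}. For $1\le a\le L$, split the times into consecutive intervals of length $k^a$, the \emph{blocks} of \emph{class} $a$. For $a\ge2$, each block of class $a$ has $k$ \emph{children} of class $a-1$. For a block $I$ of class $a$, put $e_I=e_a=J^3/|I|$. Then
\begin{equation}\label{eq:norm}
\sum_{I\text{ of class }a}1/e_I=J^{-2}.
\end{equation}

\paragraph{One expander per block.}
For $I$ of class $a$, let $\Gamma_I=\Z_{p_a}^I\times\Z_{p_a}^I$, and let $T_I$ be the first factor. The coordinate of $T_I$ indexed by $j\in I$ is the \emph{symbol at time $j$}.

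\begin{lemma}\label{lem:gen}
There are $h=\lceil32\ln|\Gamma_I|\rceil$ elements $\gamma_1,\dots,\gamma_h\in\Gamma_I$ such that
\begin{enumerate}
\item[(a)] every nontrivial character has average of modulus at most $1/2$ on them, and
\item[(b)] if $\sum_ic_i\gamma_i$ is a nonzero element of $T_I$, with $c\in\Z^h$, then $\|c\|_1=\Omega(\log|\Gamma_I|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose them uniformly and independently, as in~\cite{AR94}. By Hoeffding's inequality and a union bound, (a) fails with probability at most $4/|\Gamma_I|$. If $r$ is a small constant times $\log|\Gamma_I|$, at most $\binom{2h+r}{r}\le|\Gamma_I|^{1/4}$ vectors have $\|c\|_1\le r$. For each of them, $\sum_ic_i\gamma_i$ is either identically zero or uniform. In the latter case it lies in $T_I$ with probability $|\Gamma_I|^{-1/2}$.
\end{proof}

The graph $H_I$ has vertices $(u,i,r)$ with $u\in\Gamma_I$, $i\in[h]$, and $0\le r<e_I$. If $r<e_I-1$, the \emph{successor} of $(u,i,r)$ is $(u,i,r+1)$. The successors of $(u,i,e_I-1)$ are the vertices $(u+\gamma_i,i',0)$ for all $i'$. Each vertex is joined to its successors by undirected edges. Translations of $u$ are automorphisms of $H_I$.

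Give the edges of the Cayley graph length $e_I$, and place $(u,i,r)$ at distance $r+\frac12$ along the edge from $u$ to $u+\gamma_i$. A step in $H_I$ moves this point by at most $1$. By Lemma~\ref{lem:gen}(b),
\begin{equation}\label{eq:far}
\mathrm{dist}_{H_I}(y,y+\sigma)=\Omega(e_I|I|\log Q)=\Omega(J^3\log Q)\qquad\text{for every vertex $y$ and $0\ne\sigma\in T_I$.}
\end{equation}

\paragraph{The directed graph.}
A \emph{state} is a tuple $x=(x_I)$ with $x_I\in V(H_I)$ for every block $I$. Two states are \emph{adjacent} if they agree outside a single class and, in each block of that class, are equal or joined by an edge. The \emph{$j$-prefix} of $x$ is obtained by forgetting all $x_I$ with $\min I>j$ and all symbols at times greater than $j$. Two prefixes are adjacent if they come from adjacent states. Let $\pi_j$ be the map that adds $1$ to the symbol at time $j$ in each of the $L$ blocks containing $j$.

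The directed graph $D$ has vertices $(x,z)$, where $x$ is a state and $z\in[Q]^J$. It has an edge of \emph{level} $j$ from $(x,z)$ to $(x',z')$ if $z_i=z_i'$ for all $i<j$ and one of the following holds:
\begin{enumerate}
\item[(A)] $z_j<z'_j$, and the $j$-prefixes of $x$ and $x'$ are adjacent;
\item[(B)] $x'$ has the same $j$-prefix as $\pi_j^sx$ for some $1\le s\le S$.
\end{enumerate}
Since $\log(|\Gamma_I|h)\le3|I|\log Q$ and $\sum_I|I|=LJ$, the number $N$ of vertices satisfies $\log N\le5LJ\log Q$.

\begin{lemma}\label{lem:girth}
The girth of $D$ is $\Omega(LJ^3\log Q)$.
\end{lemma}
\begin{proof}
Take a cycle of length $g$. We may assume $g<Q^{L/4}$. Assign each edge a level and a type, and let $j$ be the least level. Edges of higher level preserve $z_j$, and edges of type (A) and level $j$ increase it. So some edge has type (B) and level $j$. The sum $s^*$ of the values $s$ on such edges satisfies $1\le s^*<Q^{L/2}$, so fewer than $L/2$ of the primes $p_a$ divide it.

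For each block $I\ni j$, follow $x_I$ modulo the symbols at times greater than $j$. Edges of type (B) and higher level do not move it, and those of level $j$ translate it. An edge of type (A) moves it by at most one step, and does so for at most one $I\ni j$. Since translations are automorphisms, these steps form a walk in $H_I$ from some $y$ to $y+\sigma$, where $\sigma\in T_I$ has symbol $-s^*$ at time $j$. For more than $L/2$ blocks we have $\sigma\ne0$, and \eqref{eq:far} applies.
\end{proof}

Sections~\ref{sec:labels} and~\ref{sec:count} prove the following.

\begin{lemma}\label{lem:fvs}
Every feedback vertex set of $D$ has size $\Omega(N\sqrt L/J^2)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:girth}]
Take the largest $L$ with $J^{400}\le n^{1/(5LJ)}$, and put $Q=\lfloor n^{1/(5LJ)}\rfloor$. Then $N\le n$ and $LJ\log Q=\Theta(\log n)$. Since $\log J=8L\log L$, we have $L=\Theta(\log\log n/\log\log\log n)$. By Lemmas~\ref{lem:girth} and~\ref{lem:fvs}, the size of any feedback vertex set, multiplied by $g/N$, is $\Omega(\sqrt L\cdot LJ\log Q)=\Omega(\Lambda(n))$.
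\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Apply Theorem~\ref{thm:girth} with $\lfloor\sqrt{n/2}\rfloor$ in place of $n$. Replace each vertex by a directed path of $N$ edges, with incoming edges at its start and outgoing edges at its end. Add isolated vertices to reach $n$ vertices. There are at most $2N^2$ edges, and the girth is at least $gN$. With $\Delta=\lfloor gN/3\rfloor$, an LDD must therefore destroy every cycle. Mapping each deleted edge to the vertex whose path contains its tail gives a feedback vertex set. If the loss is $\ell$, this set has expected size at most $2N^2\ell/\Delta=O(\ell N/g)$. Hence $\ell=\Omega(\Lambda(n))$.
\end{proof}

\section{From Acyclic Sets to Labels}\label{sec:labels}

Fix a set $A$ of $(1-\beta)N$ vertices that induces an acyclic subgraph of $D$. We convert a topological order of $A$ into a sequence of labelings, using the following lemma.

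\begin{lemma}\label{lem:slice}
Let $\sim$ be a symmetric and reflexive relation on a finite set $Y$, and let $F\subseteq Y\times[Q]$. Suppose the elements of $F$ have distinct ranks in $[N]$, and that $(y,z)$ has smaller rank than $(y',z')$ whenever $y\sim y'$ and $z<z'$. Call $(y,z)\notin F$ a \emph{hole} if $F$ has some element over $y$, that is, with first coordinate $y$. Then we can discard at most $2\cdot\#\text{holes}+O(|Y|\sqrt Q\log N)$ elements of $F$ and label the rest so that, for labeled $(y,z)$ and $(y',z)$:
\begin{enumerate}
\item[(a)] if $y\sim y'$, the labels are equal;
\item[(b)] if all ranks over $y$ are smaller than all ranks over $y'$, the labels are different.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the binary tree of dyadic intervals of ranks, which has depth $O(\log N)$. Suppose an interval $X$ contains the ranks of $\mu=\mu(y,X)\ge1$ elements over $y$. These are consecutive among the elements over $y$. Let $z^-$ and $z^+$ be the second coordinates of the preceding and following elements, taking $0$ and $Q+1$ if there are none. Put $\nu(y,X)=z^+-z^--1$. If $y'\sim y$, every $(y',z')$ with rank in $X$ has $z^-\le z'\le z^+$. Hence $\mu(y',X)\le\nu(y,X)+2$.

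Give each interval an independent real number $q_X$ with $\Pr[q_X\ge t]=\min\{1,\sqrt Q/t\}$. Each element $(y,z)$ descends from the root towards its rank, acting as follows at $X$.
\begin{itemize}
\item If $q_X<\mu$, it \emph{continues} to a child of $X$. However, the last element over $y$ in the left child is discarded.
\item Otherwise it \emph{halts}. It receives the label $X$ if $\nu+2\le q_X<Q/2$, and is discarded if not.
\end{itemize}
Every element that reaches a leaf halts there.

For (a), suppose both elements are at $X$. If one receives the label $X$, the other halts too, by the inequality above. If both continue, with $(y,z)$ going left and $(y',z)$ going right, then all later elements over $y$ outrank $(y',z)$. So $(y,z)$ is last in the left child and was discarded, a contradiction. For (b), a common label $X$ would contain all ranks over $y$ from $z$ on and all ranks over $y'$ up to $z$. Then $\nu(y,X)+\nu(y',X)>Q$, contradicting $q_X<Q/2$.

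Now fix $y$ and count discarded elements. Continuing requires $\mu>\sqrt Q$, so the first rule discards at most $\sqrt Q$ elements per depth. The event $q_X\ge Q/2$ discards $O(\sqrt Q\log N)$ elements in expectation. Given that the elements over $y$ halt at $X$, the event $q_X<\nu+2$ is impossible if $\nu+2\le\sqrt Q$, and otherwise has probability at most $1-\mu/(\nu+2)$. It therefore discards at most $(\nu-\mu)+2\mu/\sqrt Q$ elements in expectation. The halting intervals for $y$ are disjoint, so their values $\mu$ sum to at most $Q$. Each hole is counted in $\nu-\mu$ for at most two of them, namely those containing the nearest element on either side. Some outcome does at least as well as the expectation.
\end{proof}

\begin{lemma}\label{lem:labels}
There are functions $\lambda_1,\dots,\lambda_J$ on $V(D)$, with a special value $\bot$, such that:
\begin{enumerate}
\item[(L1)] $\lambda_j(x,z)$ depends only on $z$ and the $j$-prefix of $x$.
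\item[(L2)] If $x,x'$ are adjacent and neither $\lambda_j(x,z)$ nor $\lambda_j(x',z)$ is $\bot$, then they are equal.
\item[(L3)] If $\lambda_j(x,z)\ne\bot$ and $1\le s\le S$, then $\lambda_j(\pi_j^sx,z)\ne\lambda_j(x,z)$.
\item[(L4)] The fraction of vertices on which some $\lambda_j$ equals $\bot$ is at most $3\beta+o(J^{-2})$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each $j$, project $(x,z)$ to $(y,z_j)$, where $y$ consists of the $j$-prefix of $x$ and $z_1,\dots,z_{j-1}$. All fibers have the same size. Let $y\sim y'$ if the prefixes are adjacent and the other entries agree. Let $F_j$ be the projection of $A$. Rank each element of $F_j$ by the position of one of its preimages in a topological order of $A$. The edges of type (A) give the hypothesis of Lemma~\ref{lem:slice}. Let $\lambda_j$ be the resulting label, or $\bot$ if the projection is discarded or not in $F_j$. Then (L1) and (L2) hold, and (L3) follows from part (b) and the edges of type (B).

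If a vertex projects to a hole at time $j$, then it is not in $A$, and $j$ is the first time at which its projection is outside $F_j$. So the densities of holes sum to at most $\beta$ over all $j$. The fraction in (L4) is thus at most $\beta+2\beta+O(J\log N/\sqrt Q)$.
\end{proof}

A vertex is \emph{dead} if some $\lambda_j$ equals $\bot$ on it, and \emph{alive} otherwise. Let $\delta/J^2$ be the fraction of dead vertices. To prove Lemma~\ref{lem:fvs}, it suffices to show $\delta=\Omega(\sqrt L)$. We assume from now on that $\delta\le\sqrt L$. For a block $I$, write $W_I=(\lambda_1,\dots,\lambda_{\max I})$.

\paragraph{A random torus.}
Choose $z$ uniformly. Independently for each block $I$, choose a walk $y_I(0),\dots,y_I(e_I)$ in $H_I$ that starts at a uniform vertex and repeatedly moves to a uniform successor. We call these choices the \emph{environment}. Let $\Theta=\prod_I\Z_{2e_I}$. Identify $\theta\in\Theta$ with the vertex $(x,z)$ in which $x_I=y_I(|\theta_I|)$, where $|\theta_I|\in[0,e_I]$ is the cyclic distance to $0$. Probabilities are over the environment and a uniform $\theta$ unless stated otherwise.

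A \emph{$C$-line}, for a block $C$, is a cycle in $\Theta$ obtained by varying only $\theta_C$. Each $y_I(t)$ is uniform, which gives the following \emph{stationarity}. Every fixed $\theta$ is a uniform vertex of $D$, and the joint law of the labels along a $C$-line is the same for all $C$-lines.

The \emph{outside} of $I$ consists of the environment and all $\theta_C$ with $C\not\subseteq I$. Given the outside, let $\sep_I$ be the total variation distance between the laws of $W_I$ for $\theta_I=0$ and for $\theta_I=e_I$, where the coordinates $\theta_C$ with $C\subsetneq I$ are uniform. Let $\sigma_a$ be the average of $\E[\sep_I]$ over the blocks of class $a$.

\begin{lemma}\label{lem:sep}
We have $\sum_a\sigma_a\ge L/70$.
\end{lemma}
\begin{proof}
Take a uniform vertex of $D$, and write $x_I=(u_I,i_I,r_I)$. By the Chinese remainder theorem, $\pi_j$ permutes the values of the $L$ symbols at time $j$ in a single cycle. By (L3), each label other than $\bot$ occupies at most a $1/S$ fraction of this cycle. So given everything but these symbols, $\lambda_j$ has entropy at least $(1-o(1))\log S\ge\frac L5\log Q$. Let $h_{j,I}$ be the entropy of $\lambda_j$ given everything but the symbol of $I$ at time $j$. Han's inequality gives $\sum_{I\ni j}h_{j,I}\ge\frac L5\log Q$.

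Let $h_I$ be the mutual information between $W_I$ and $u_I$, given everything but $u_I$. Reveal the second factor of $u_I$, and then its symbols in order of time. For $j\in I$, the label $\lambda_j$ is determined by $W_I$ and does not depend on later symbols. So the chain rule gives $h_I\ge\sum_{j\in I}h_{j,I}$, and hence
\begin{equation}\label{eq:info}
\sum_Ih_I\ge\tfrac15LJ\log Q .
\end{equation}

We now bound $h_I$ from above. A walk of $e_I$ steps preserves $r_I$ and moves $(u,i)$ to $(u+\gamma_i,i')$, with $i'$ uniform. By Lemma~\ref{lem:gen}(a), two such moves shrink the $L^2$ norm of a mean-zero function by a factor of at least $2$. So a set of density $\alpha$ separates the endpoints of two moves with probability at least $\alpha(1-\alpha)$, and of one move with probability at least $\alpha(1-\alpha)/2$. It separates two independent points with probability $2\alpha(1-\alpha)$. By integrating over level sets, any $\ell_1$-valued function has expected distance at most $4$ times larger across an independent pair than across one move.

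Let $O$ be the outside of $I$ without the walk $y_I$. Fix $O$ and $r_I$, and apply this to the map that sends $(u_I,i_I)$ to the conditional law of $W_I$. By convexity of total variation distance and~\eqref{eq:fano},
\[ \mathrm I(W_I;u_I,i_I\mid r_I,O)\le4\,\E[\sep_I]\cdot3|I|\log Q+\log2 . \]
Conditioning also on the coordinates $\theta_C$ with $C\subsetneq I$ increases the left side by at most their entropy. That entropy is at most $|I|\log(2J^3)\le0.01|I|\log Q$. Thus $h_I\le(12\,\E[\sep_I]+0.02)\,|I|\log Q$. Combining this with \eqref{eq:info} gives $\sum_a\sigma_a\ge0.015L$.
\end{proof}

\section{Counting Dead Vertices}\label{sec:count}

\subsection{Changes and Defects}

On a $C$-line, a \emph{change} is a pair of cyclically consecutive alive points whose sequences $(\lambda_1,\dots,\lambda_J)$ differ. If there is a change, the changes split the alive points of the line into as many \emph{runs}. The size of a run is its number of points. Let $\phi_C$ be the expected number of changes on a $C$-line, divided by $2e_C$. The next proof grows the alive set one direction at a time; compare the bounds for the discrete torus in~\cite{BKLO08}.

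\begin{lemma}\label{lem:flux}
For every class, the sum of $\phi_C$ over its blocks is at most $\delta/J^2$.
\end{lemma}
\begin{proof}
Fix the environment, and let $v_1,v_2,\dots$ be the unit vectors of $\Theta$ for the blocks of the class. Let $A_0$ be the set of alive points, and let $A_i=A_{i-1}\cup(A_{i-1}+v_i)$. Alive points that differ by a $\{-1,0,1\}$-combination of these vectors have the same labels, by (L2). So each point of $A_i$ inherits well-defined labels from $A_0$. For the same reason, if $\theta$ and $\theta+v_i$ both lie in $A_{i-1}$, their labels agree. Each change of $A_{i-1}$ in direction $v_i$ therefore produces its own point of $A_i\setminus A_{i-1}$. Adding labeled points to a line cannot reduce its number of changes. So the total number of changes of $A_0$ in these directions is at most $|\Theta\setminus A_0|$.
\end{proof}

Let $C$ be a block of class less than $a$. Let $I\supset C$ be the block of class $a$, and let $I'$ be the child of $I$ containing $C$. At scale $a$, a run of a $C$-line is \emph{tiny} if its size is less than $e_a/R^2$, and \emph{short} if its size lies in $[e_a/R^2,2Re_a)$. An \emph{$a$-defect} of the line is one of the following:
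\begin{itemize}
\item a short run;
\item a non-tiny run together with the next non-tiny run, if they agree on $W_{I'}$ and differ on $W_I$.
\end{itemize}
Its \emph{position} is the first point of the short run, or of the second run of the pair. Let $\phi_{C,a}$ be the expected number of $a$-defects on a $C$-line, divided by $2e_C$. For $c<a$, put $f_{c,a}=J^2\sum_{C\text{ of class }c}\phi_{C,a}$.

\begin{lemma}\label{lem:defects}
For every class $c$, we have $\sum_{a>c}f_{c,a}\le3\delta$.
\end{lemma}
\begin{proof}
Since $2Re_{a+1}\le e_a/R^2$, a run is short at no more than one scale. In a defect pair, all runs between the two members are smaller than both. A smallest member, together with a direction, determines such a pair. So there are at most twice as many such pairs as runs. The first time at which the labels of the pair differ determines $a$. Hence $\sum_a\phi_{C,a}\le3\phi_C$, and Lemma~\ref{lem:flux} applies.
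\end{proof}

\subsection{Marking a Class}

Split the range $(0,e_I]$ of $\theta_I$ into $R$ \emph{windows} of length $e_I/R$. We will \emph{mark} some classes, in increasing order. Marking a class means choosing, for each of its blocks $I$ and each environment, a set $Z_I\subseteq\Theta$ with these properties:
\begin{enumerate}
\item[(Z1)] All points of $Z_I$ are dead, and membership in $Z_I$ does not depend on any $\theta_C$ with $\min C>\max I$.
\item[(Z2)] Each $I$-line has at most one point of $Z_I$ in each window, and none outside the windows.
\item[(Z3)] Given the outside of $I$, the probability of $Z_I$ is at most $1/e_I$.
\item[(Z4)] $Z_I$ is disjoint from $Z_C$ for every block $C\subsetneq I$ of a marked class.
\end{enumerate}

\begin{lemma}\label{lem:mark}
Suppose the classes in $\mathcal S\subseteq[a-1]$ are marked, where $|\mathcal S|\le\sqrt L$. Then class $a$ can be marked so that
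\[ J^2\sum_{I\text{ of class }a}\Pr[Z_I]\ \ge\ \frac{\sigma_a}2-2\sum_{c\in\mathcal S}f_{c,a}-o(1). \]
\end{lemma}
\begin{proof}
Fix a block $I$ of class $a$ and its outside. Put $e=e_I$ and $\omega=e/R$. Write the remaining coordinates as $(t,x)$, where $t=\theta_I$ and $x$ now denotes the tuple of coordinates for the blocks strictly inside $I$. Below, $C$ ranges over those of these blocks whose class is in $\mathcal S$. There are at most $J$ of them.

\paragraph{Choosing the marks.}
For a window $(\tau,\tau+\omega]$, let $B$ be the set of $x$ such that $(t,x)\in Z_C$ for some $C$ and some $t$ in the window. Call $x$ a \emph{candidate} for the window if $x\notin B$ and the sequences $W_I(\tau,x)$ and $W_I(\tau+\omega,x)$ are different and contain no $\bot$. In that case (L2) gives a first $t$ in the window such that $W_I(t,x)$ contains $\bot$. Let $\kappa$ be the sum over windows of $\Pr_x[x\text{ is a candidate}]$. The points $(t,x)$ just described have probability $\kappa/(2e)$. By a fixed rule, keep a subset $Z_I$ of them with probability $\min\{\kappa,1\}/(2e)$. Properties (Z1)--(Z4) hold. By~\eqref{eq:norm}, it remains to show that the average of $\E[\min\{\kappa,1\}]$ over $I$ is at least $\sigma_a-4\sum_cf_{c,a}-o(1)$.

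Let $\chi$ be a $\{0,1\}$-valued function of $W_I$ with $\E_x[\chi(e,x)-\chi(0,x)]=\sep_I$. For each window, put $\psi(x)=\chi(\tau+\omega,x)-\chi(\tau,x)$. If $x\notin B$ and $\psi(x)\ne0$, then $x$ is a candidate or one of the two endpoints is dead. Telescoping over the windows and using $\sep_I\le1$, we get
\begin{equation}\label{eq:kappa}
\min\{\kappa,1\}\ \ge\ \sep_I-\sum_{\text{windows}}\Big(\Pr_x[\text{an endpoint is dead}]+\big|\E_x[\mathbf 1_B\,\psi]\big|\Big).
\end{equation}
By stationarity, dead endpoints contribute at most $2R\delta/J^2=o(1)$ in expectation. We must bound the terms $\E_x[\mathbf 1_B\psi]$.

\paragraph{Moving away from the old marks.}
Fix a window. Order the blocks $C$ by $\max C$, and partition $B$ into sets $B_C$ according to the first block that witnesses membership. Since $2Re+1\le e_C/R$, property (Z2) gives the following sparsity bound:
\begin{equation}\label{eq:sparse}
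\text{among any $2Re+1$ consecutive values of $x$ in direction $C$, at most $2\omega$ lie in $B_C$.}
\end{equation}
Choose $U\in[Re]$ uniformly. For $x\in B_C$, let $x^\pm$ be obtained by adding $\pm U$ to coordinate $C$. Let $I'$ be the child of $I$ containing $C$. For $t\in\{\tau,\tau+\omega\}$, let $\rho_t$ be the indicator of $W_{I'}(t,x)=W_{I'}(t,x^+)$. We claim that usually
\begin{equation}\label{eq:star}
\chi(t,x)=\rho_t\,\chi(t,x^+)+(1-\rho_t)\,\chi(t,x^-).
\end{equation}
Suppose \eqref{eq:star} fails, all three points are alive, and neither $(t,x)$ nor $(t,x^+)$ lies in a tiny run of their $C$-line.
\begin{itemize}
\item If $\rho_t=0$, the run of $(t,x)$ contains neither of the other two points, so it is short.
\item If $\rho_t=1$, the runs of $(t,x)$ and $(t,x^+)$ agree on $W_{I'}$ and differ on $W_I$. Either they form a defect pair, or a non-tiny run lies between them, and that run is short.
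\end{itemize}
In both cases an $a$-defect has its position within distance $Re$ of $(t,x)$. Now average over the outside. By stationarity and~\eqref{eq:sparse},
\[ \Pr[x\in B_C\text{ and \eqref{eq:star} fails at }t]\le\frac{3\delta}{J^2}+\frac{2e}{R^2}\,\phi_C+2\omega\,\phi_{C,a}. \]
Sum over $C$, both values of $t$, and the $R$ windows, and average over the $J/|I|$ blocks $I$. Since $e|I|/J=J^2$, Lemma~\ref{lem:flux} bounds the total by
\begin{equation}\label{eq:fail}
\frac{6R\delta}{J}+\frac{4|\mathcal S|\delta}{R}+4\sum_{c\in\mathcal S}f_{c,a}=4\sum_{c\in\mathcal S}f_{c,a}+o(1).
\end{equation}
Each failure changes $\psi(x)$ by at most $1$. So, at the cost \eqref{eq:fail}, we may replace $\psi(x)$ on $B_C$ by the expression obtained from \eqref{eq:star}, namely
\[ (\rho_{\tau+\omega}-\rho_\tau)\big(\chi(\tau,x^+)-\chi(\tau,x^-)\big)+\rho_{\tau+\omega}\,\psi(x^+)+(1-\rho_{\tau+\omega})\,\psi(x^-). \]

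\paragraph{Cancellation.}
Fix the outside again. Multiply this expression by $\mathbf 1_{B_C}(x)$, average over $x$ and $U$, and change variables from $x$ to $x^\pm$. The first term becomes $\E_x[\chi(\tau,x)\,\xi_C(x)]$, and the other two become $\E_x[\psi(x)\,\zeta_C(x)]$. Here $\xi_C$ sums to zero along direction $C$, and $|\xi_C|,|\zeta_C|\le b_C$, where
\[ b_C(x)=\frac1{Re}\,\#\big\{(t,x')\in Z_C:\ t\in(\tau,\tau+\omega],\ x'\text{ is $x$ shifted in direction $C$ by one of }\pm1,\dots,\pm Re\big\}. \]
By (L1) and (Z1), $\xi_C$ depends only on the coordinates inside $I'$ and earlier children of $I$. Let $\xi_{I'}=\sum_{C\subseteq I'}\xi_C$. If $I''$ precedes $I'$, then $\xi_{I''}$ is constant in every direction $C\subseteq I'$. Hence the $k$ functions $\xi_{I'}$ are pairwise orthogonal.

By (Z2), $b_C\le2\omega/(Re)=2/R^2$. By (Z3), the mean of $b_C$ given all coordinates not inside $C$ is at most $2\omega/e_C$. By (Z1), $b_C$ does not depend on the coordinates inside later blocks of its class. So for any family of blocks of one class, with $\mu=\sum2\omega/e_C$, expanding the square gives
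\[ \E_x\Big[\Big(\sum b_C\Big)^2\Big]\le\frac{2\mu}{R^2}+\mu^2 . \]
For the blocks of one class inside a child $I'$, we have $\mu=2/(Rk)$, and the bound is at most $8/(R^3k)$. For those inside $I$, we have $\mu=2/R$, and the bound is at most $8/R^2$. The triangle inequality over the at most $\sqrt L$ classes, together with orthogonality, gives
\[ \Big\|\sum_C\xi_C\Big\|_2^2=\sum_{I'}\|\xi_{I'}\|_2^2\le\frac{8L}{R^3},\qquad\Big\|\sum_C\zeta_C\Big\|_2^2\le\frac{8L}{R^2}. \]
By Cauchy--Schwarz, the $\xi$-terms contribute at most $R\sqrt{8L/R^3}=o(1)$ over all windows. The $\zeta$-terms contribute at most
\[ \frac{\sqrt{8L}}R\sum_{\text{windows}}\sqrt{\Pr_x[\psi\ne0]}\ \le\ \Big(\frac{8L}R\sum_{\text{windows}}\Pr_x[\psi\ne0]\Big)^{1/2}. \]
If $\psi(x)\ne0$, then an endpoint is dead or the $I$-line has a change between the endpoints. So the last sum has expectation at most $2e\phi_I+o(1)$, whose average over $I$ is at most $2\delta+o(1)$ by Lemma~\ref{lem:flux}. By concavity, the $\zeta$-terms contribute $O(\sqrt{L(\delta+1)/R})=o(1)$ on average. Substituting these bounds and \eqref{eq:fail} into \eqref{eq:kappa} completes the proof.
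\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fvs}]
Let $\sigma=1/140$. By Lemma~\ref{lem:sep}, at least $\sigma L$ classes have $\sigma_a\ge\sigma$. Go through these classes in increasing order, starting with $\mathcal S=\emptyset$. If $\sum_{c\in\mathcal S}f_{c,a}\le\sigma/8$, mark class $a$ using Lemma~\ref{lem:mark} and add it to $\mathcal S$. Otherwise skip it. Stop if $|\mathcal S|$ reaches $\lfloor\sqrt L\rfloor$.

Suppose first that $|\mathcal S|$ never reaches this value. Then at least $\sigma L-\sqrt L$ classes were skipped. Lemma~\ref{lem:defects} gives $(\sigma L-\sqrt L)\,\sigma/8\le3\delta\sqrt L$, so $\delta=\Omega(\sqrt L)$.

Otherwise, each of the $\lfloor\sqrt L\rfloor$ marked classes has $J^2\sum_I\Pr[Z_I]\ge\sigma/4-o(1)$. The sets for nested blocks are disjoint by (Z4). If $C$ and $I$ are disjoint blocks and $C$ comes first, then (Z1) and (Z3) give $\Pr[Z_C\cap Z_I]\le1/(e_Ce_I)$. By~\eqref{eq:norm}, these overlaps sum to at most $L/J^4$. All marked points are dead, so
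\[ \delta\ge\lfloor\sqrt L\rfloor\,(\sigma/4-o(1))-L/J^2=\Omega(\sqrt L). \]
In both cases (L4) gives $\beta=\Omega(\sqrt L/J^2)$.
\end{proof}

\end{document}
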